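\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Cc{\mathcal{C}}
\def\Nc{\mathcal{N}}
\def\Poly{\mathrm{Poly}}
\def\Imp{\mathrm{Imp}}
\def\rot{\mathrm{rot}}
\def\mub{\mu_{\mathrm{bif}}}
\def\eps{\varepsilon}
\def\ol{\overline}
\def\sm{\setminus}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[On the support of the bifurcation measure]{On the topology of the support of the bifurcation measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For polynomials of degree $d\ge 3$, the role of the boundary of the Mandelbrot set is played by the support of the bifurcation measure.
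We prove that this set is connected and cannot be disconnected by removing finitely many points.
It is locally connected at almost every point, but not at every point.
The continua that hold it together come from a surgery that moves one critical cut while all other cuts stay frozen.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about parameter spaces of polynomials is modeled on the Mandelbrot set $\mathcal M$.
Douady and Hubbard \cite{DH} proved that $\mathcal M$, and hence $\partial\mathcal M$, is connected, and they conjectured that it is locally connected.
In higher degree, a polynomial can lie on the boundary of the connectedness locus although only one of its critical points bifurcates.
The bifurcation measure of Bassanelli--Berteloot \cite{BB} and Dujardin--Favre \cite{DF} singles out a much smaller set, on which all critical points bifurcate at once.
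In this paper, we decide whether the theorem and the conjecture of Douady and Hubbard carry over to that set.

We first fix the terminology and state the result.
After that, we compare it with earlier work and give two applications.

Let $\Poly_d\cong\C^{d-1}$ be the space of monic centered polynomials of degree $d$, and let $\Cc_d\subset\Poly_d$ be the connectedness locus.
A polynomial is \emph{Misiurewicz} if all its critical points are strictly preperiodic.
Write $\Sigma_d$ for the closure of the set of Misiurewicz polynomials in $\Poly_d$.
By \cite{DF}, the set $\Sigma_d$ is the support of the bifurcation measure $\mub$, and it is also the Shilov boundary of $\Cc_d$.
In particular, $\Sigma_2=\partial\mathcal M$.
A space is \emph{locally connected at a point} if this point has arbitrarily small connected neighborhoods, not necessarily open.

\begin{Mthm}
Let $d\ge 3$.
\begin{enumerate}
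\item The set $\Sigma_d$ is connected. Moreover, $\Sigma_d\sm S$ is connected for every finite set $S$.
\item The set $\Sigma_d$ is locally connected at $\mub$-almost every point.
\item There is a polynomial in $\Sigma_d$, with a parabolic fixed point, at which $\Sigma_d$ is not locally connected.
\end{enumerate}
\end{Mthm}

As far as we know, none of the three claims was known for any $d\ge3$.
The second half of (1) is false for $d=2$, since $\partial\mathcal M$ has cut points.
We do not decide whether $\Sigma_d$ is path connected.

The locus $\Cc_d$ itself is connected, by Branner--Hubbard \cite{BH} for $d=3$ and by Lavaurs \cite{La} in general.
This does not imply (1).
For example, the set $\{|z|\le2,\ |w|\le 2,\ |zw|\le 2\}\subset\C^2$ is star-shaped and polynomially convex, and its Shilov boundary consists of two disjoint tori.
Lavaurs also proved that $\Cc_3$ is not locally connected; see \cite{EY,Wa} for related results.
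Claim (3) says that the failure persists after all maps with attracting cycles, and all other maps outside the Shilov boundary, have been discarded.
Recent work on which cubic polynomials with a neutral fixed point belong to $\Sigma_3$ includes \cite{IM,ACC}.

Our approach to (1) and (2) bears some resemblance to the critical renormalization of Blokh, Ha\"issinsky, Oversteegen and Timorin \cite{BHOT}, which in turn extends a surgery of Branner and Douady \cite{BD}.
There, a critical point that falls on a repelling cycle is isolated by a cut made of two external rays.
The polynomial is then altered in sectors, called carrots, which every orbit visits a bounded number of times.
The result is a polynomial of lower degree, so that the isolated critical point is no longer a degree of freedom.
We isolate $d-2$ critical points by cuts and use a different surgery to move the one that remains.
This produces continua in $\Sigma_d$, which we then chain together.

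\subsection{Collet--Eckmann polynomials}
Claim (2) holds at an explicit class of points.
This class contains all Misiurewicz polynomials.

\begin{cor}\label{c:tce}
Suppose that $P\in\Sigma_d$, where $d\ge 3$, has only repelling cycles and satisfies the topological Collet--Eckmann condition.
Then $\Sigma_d$ is locally connected at $P$.
\end{cor}

\subsection{Combinatorial models}
The local connectivity conjecture says that $\partial\mathcal M$ is a quotient of the circle of external angles.
In degree $d$, the circle is replaced by the space of critical portraits.
This space parameterizes $\mub$-almost all of $\Sigma_d$ \cite{DF}, and the parameterization is continuous on a set of full measure \cite{GV}.
One might therefore hope that $\Sigma_d$ is a quotient of it.

\begin{cor}\label{c:model}
For $d\ge 3$, there is no continuous map from the space of degree $d$ critical portraits onto $\Sigma_d$.
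\end{cor}

Both corollaries are proved in Section \ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

From now on, $d\ge3$ is fixed, and $\Sigma=\Sigma_d$.
For $\theta\in\R$ or $\theta\in\R/\Z$, set $\sigma(\theta)=d\theta\in\R/\Z$.
Clearly, $\Sigma\subset\Cc_d$, and no map in $\Sigma$ has an attracting cycle.

\subsection{Rays}
Let $G_P$ be the Green function of $P\in\Poly_d$; its values are called \emph{potentials}.
Let $h(P)$ be the largest potential of a critical point.
The sets $\{P\mid h(P)\le h_0\}$ are compact \cite{BH}.
The B\"ottcher coordinate $\varphi_P$ is defined on $\{G_P>h(P)\}$ and is holomorphic in both variables.

The \emph{ray} of argument $\theta$ is the gradient line of $G_P$ that comes from infinity in direction $\theta$.
It is followed down until it meets an iterated preimage of a critical point.
If this never happens, then the ray is \emph{smooth}.
Write $R_P(\theta,\eps)$ for its point of potential $\eps$, and $R_P(\theta,0)$ for its landing point.

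If $P\in\Cc_d$, then every periodic ray lands at a repelling or parabolic point.
Every such periodic point is a landing point, and all rays landing on one cycle have the same period \cite{Mi}.
Let $\Pi(P)$ be the set of periods of rays that land on a parabolic cycle, or on a repelling cycle contained in a critical orbit.
This set is finite.

\begin{thm}[\cite{DH}, {\cite[Appendix B]{GM}}]\label{t:stab}
Suppose that a smooth ray of $P$ with rational argument $\theta$ lands at a point $z$.
Assume that the orbit of $z$ ends in a repelling cycle and contains no critical points.
Then, for $f$ near $P$, the ray of argument $\theta$ is smooth and lands at the holomorphic continuation of $z$.
The point $R_f(\theta,\eps)$ is holomorphic in $f$ and jointly continuous in $f$ and $\eps\ge0$.
\end{thm}

\subsection{Families with marked critical points}
A \emph{marked polynomial} is a map in $\Poly_d$ together with a list $c_1,\dots,c_{d-1}$ of its critical points, repeated according to multiplicity.
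Marked polynomials form an affine space of dimension $d-1$.
A \emph{relation} for $c_i$ is an equation $P^{k+n}(c_i)=P^k(c_i)$ with $n\ge1$.

\begin{lem}\label{l:fin}
Only finitely many marked polynomials satisfy a given relation for every $c_i$.
The same is true if, for one index $j$, the relation is replaced with the equation $\varphi_P(P(c_j))=w$, where $|w|>1$.
\end{lem}

\begin{proof}
In the first case, the solutions form a bounded algebraic set.
In the second case, they form an analytic subset of the open set $\{G_P(P(c_j))>h(P)\}$.
This subset is compact, since $h(P)=G_P(c_j)=\frac1d\log|w|$ on it.
A compact analytic subset of an open set in $\C^{d-1}$ is finite.
\end{proof}

\begin{lem}\label{l:montel}
Let $P_\lambda$ be a holomorphic family of degree $d$ polynomials over a disk centered at $0$, with a critical point $c(\lambda)$ that depends holomorphically on $\lambda$.
Suppose that the functions $\lambda\mapsto P_\lambda^m(c(\lambda))$ do not form a normal family near $0$.
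Then $c(\lambda)$ is eventually mapped to a repelling cycle for some $\lambda\ne0$ arbitrarily close to $0$.
\end{lem}

\begin{proof}
Choose a repelling cycle of $P_0$, of period at least $3$, that does not meet the orbit of $c(0)$.
Continue it holomorphically and apply Montel's theorem.
\end{proof}

\subsection{Critical portraits}
A \emph{critical portrait} is a collection $\Theta$ of finite sets $\Theta_k\subset\R/\Z$ with the following properties.
Their convex hulls in the closed unit disk are pairwise disjoint; each $\Theta_k$ has at least two points and is mapped by $\sigma$ to one point; and $\sum(|\Theta_k|-1)=d-1$.
The part of the circle outside the sets $\Theta_k$ splits into $d$ \emph{unlinked classes}, consisting of points not separated by any $\Theta_k$.
The topology on portraits is generated by the conditions that a given compact set lie in one unlinked class \cite{Ki}.

Suppose that all critical points of $P$ escape, and that each of them is the endpoint of as many rays as its local degree.
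The arguments of these rays form the \emph{portrait of $P$}.
The \emph{impression} of $\Theta$ consists of all limits in $\Cc_d$ of such polynomials whose portraits tend to $\Theta$.

\begin{thm}[\cite{BFH}, {\cite[Section 5]{Ki}}]\label{t:kiwi}
Suppose that all angles of a critical portrait $\Theta$ are strictly preperiodic.
Then there is a unique Misiurewicz polynomial $P_\Theta\in\Poly_d$ such that, for every $k$, the rays with arguments in $\Theta_k$ land at a common critical point.
The impression of $\Theta$ is $\{P_\Theta\}$.
\end{thm}

Every Misiurewicz polynomial $P$ has the form $P_\Theta$.
Indeed, for each critical point $c$, choose a ray landing at $P(c)$ and take the arguments of its preimages that land at $c$.

The next theorem is used only in Corollary \ref{c:tce} and claim (2).
Its first part is from \cite{DF}, and its second part is from \cite{GV}.

\begin{thm}\label{t:tce}
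Almost every polynomial with respect to $\mub$ has only repelling cycles and satisfies the topological Collet--Eckmann condition.
An impression that contains a polynomial with these two properties consists of affine conjugates of that polynomial; in particular, it is finite.
\end{thm}

\subsection{Parabolic implosion}
The following theorem is used only in claim (3).

\begin{thm}[\cite{La,Do,Sh}]\label{t:lav}
Let $g(z)=z+az^2+\cdots$, with $a\ne0$, be a polynomial of degree $d$, and let $B$ be the parabolic basin of $0$.
There are open holomorphic maps $\Phi:B\to\C$ and $\Psi:\C\to\C$ such that $\Phi\circ g=\Phi+1$, $g(\Psi(w))=\Psi(w+1)$, the set $\Phi(B)$ contains a right half-plane, and the following holds.
For $\tau\in\R$, set $L_\tau=\Psi(\Phi+\tau)$.
If degree $d$ polynomials $f_m\to g$ satisfy
$$
f_m(0)=0,\qquad f_m'(0)=e^{2\pi i/(k_m-\tau)}
$$
with integers $k_m\to+\infty$, then $f_m^{k_m}\to L_\tau$ locally uniformly on $B$.
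\end{thm}

\section{Systems of cuts}\label{s:cuts}

This section introduces coordinates on the space of portraits and states the technical result behind claims (1) and (2).

\subsection{Cells and impressions}
Fix integers $m_1,\dots,m_{d-1}$ between $1$ and $d-1$.
For $x\in\R^{d-1}$, let $\ell_i(x)$ be the chord of the unit disk with endpoints $x_i$ and $x_i+m_i/d$ in $\R/\Z$.
A \emph{cell} $\Omega$ is a component of the set of $x$ for which the $d-1$ closed chords are pairwise disjoint, for some choice of the $m_i$.

Two chords share an endpoint on a periodic family of hyperplanes, along which $x_i-x_j$ is a constant in $\frac1d\Z$.
Hence a cell is open, convex, invariant under translations along $(1,\dots,1)$, and bounded modulo these translations.
Up to integer translations, there are finitely many cells.

For $x\in\ol\Omega$, group the endpoints of the chords according to the components of $\bigcup\ell_i(x)$.
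Call the resulting collection $\Theta(x)$.

\begin{lem}\label{l:cells}
\begin{enumerate}
\item The collection $\Theta(x)$ is a critical portrait that depends continuously on $x\in\ol\Omega$.
\item Every critical portrait equals $\Theta(x)$ for some cell $\Omega$ and some $x\in\ol\Omega$.
\item For every cell $\Omega$ and every angle $\theta$, there is $x\in\ol\Omega$ such that $\Theta(x)$ consists of the single set $\theta+\frac1d\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $x\in\Omega$, the chords cut the disk into $d$ regions.
Each region meets the circle in arcs whose total length is a positive multiple of $1/d$, and so equals $1/d$.
If, at a point of $\ol\Omega$, two chords coincided or several chords formed a loop, then at nearby points of $\Omega$ some region would have very short arcs.
Thus the chords always form a forest with $d-1$ edges, and $\Theta(x)$ is a critical portrait.
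Its unlinked classes are the traces of the $d$ regions on the circle, which gives continuity.

(2) Let $\theta_1,\dots,\theta_r$ be one of the sets of the portrait, in positive cyclic order.
For $k=2,\dots,r$, rotate the chord $\theta_1\theta_k$ by $-k\eps$.
Do this for every set.
For small $\eps>0$, the resulting $d-1$ chords are disjoint.
Now let $\eps\to0$.

(3) Take a vertex of the polytope $\ol\Omega/\R(1,\dots,1)$.
At this vertex all differences $x_i-x_j$ lie in $\frac1d\Z$.
After a translation along $(1,\dots,1)$, all endpoints lie in $\theta+\frac1d\Z$.
A forest with $d-1$ edges on these $d$ points is a spanning tree.
\end{proof}

\begin{dfn}[Realization]\label{d:real}
Let $x\in\Omega$, and let $h=(h_1,\dots,h_{d-1})$ with $h_i\ge0$.
A polynomial $P\in\Poly_d$ \emph{realizes} $(x,h)$ if it has distinct critical points $c_1,\dots,c_{d-1}$ such that, for every $i$:
\begin{enumerate}
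\item the two rays whose arguments are the endpoints of $\ell_i(x)$ extend to all potentials above $h_i$, and tend to $c_i$ as the potential decreases to $h_i$;
\item if $h_i=0$, then $x_i$ is rational, and the orbit of $P(c_i)$ contains no critical points and ends in a repelling cycle.
\end{enumerate}
The union of $c_i$ and its two rays is the $i$-th \emph{cut}, and $h_i$ is the \emph{height} of this cut.
\end{dfn}

For $x\in\ol\Omega$, let $\Imp(x)$ be the set of all limits of polynomials realizing $(x^m,h^m)$, where $x^m\in\Omega$ tends to $x$, all heights are positive, and $h^m\to0$.
By Lemma \ref{l:cells}, the set $\Imp(x)$ lies in the impression of $\Theta(x)$.
A diagonal argument shows that $\{(x,P)\mid P\in\Imp(x)\}$ is closed in $\ol\Omega\times\Cc_d$.
Since $\Cc_d$ is compact, $\Imp(x)$ is upper semicontinuous in $x$.

Call $x\in\ol\Omega$ \emph{preperiodic} if all endpoints of all chords are strictly preperiodic.
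In this case, write $P_x=P_{\Theta(x)}$.
By Theorem \ref{t:kiwi}, we have $\Imp(x)\subset\{P_x\}$.

\begin{dfn}[Tame points]
A point $x\in\Omega$ is \emph{tame} if the angles $\sigma(x_i)$ are strictly preperiodic and their eventual periods $n_1,\dots,n_{d-1}$ are pairwise distinct.
We call the $n_i$ the \emph{periods of $x$}.
Given a finite set $S\subset\Sigma$, a tame point is \emph{$S$-tame} if none of its periods belongs to $\Pi(S)=\bigcup_{g\in S}\Pi(g)$.
\end{dfn}

The $S$-tame points are dense in every cell.
Here is the technical result.

\begin{thm}\label{t:main-a}
Let $U$ be a nonempty convex open subset of a cell, and let $S\subset\Sigma$ be finite.
There is a connected set
$$
N(U,S)\subset(\Sigma\sm S)\cap\bigcup_{x\in U}\Imp(x)
$$
that contains $P_x$ for every $S$-tame point $x\in U$.
\end{thm}

\subsection{Analogs and extensions}
Suppose that $d-2$ cuts of height zero, together with their images, satisfy the assumptions of \cite[Theorem 3.3]{BHOT}.
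That theorem removes the wedges behind these cuts and leaves a quadratic polynomial.
One therefore expects that moving the last cut traces out something like a piece of $\partial\mathcal M$.
In our situation, the orbits of the cuts usually enter the wedges, and the straightening theorem of \cite{BHOT} does not apply.
We build the expected continuum directly.
Our carrots stop short of the Julia set, so the estimates at root points from \cite{BHOT} are not needed.

The stretching used in Section \ref{s:carrots} is due to Branner and Hubbard \cite{BH}.
Passing from one escape region of a curve to another through landing points of parameter rays is a technique of Arfeux and Kiwi \cite{AK}; see also \cite{BM}.
They work in a single curve and have to pass through parabolic maps.
We avoid such passages by changing the curve.

\subsection{Plan of the paper}
Section \ref{s:unfold} shows how to raise a cut of height zero.
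The surgery is performed in Section \ref{s:carrots}.
Section \ref{s:chains} chains the resulting continua and proves Theorem \ref{t:main-a}.
Section \ref{s:walls}, which is independent of Sections \ref{s:cuts}--\ref{s:chains}, deals with claim (3).
The Main Theorem and its corollaries are deduced in Section \ref{s:proof}.

\section{Unfolding}\label{s:unfold}

\begin{lem}\label{l:unfold}
Suppose that $P$ realizes $(x,h)$, and that at most one height is positive.
Let $J=\{i\mid h_i=0\}$.
For every sufficiently small vector $\eps$ with $\eps_i\ge0$ for $i\in J$ and $\eps_i=0$ otherwise, there is a polynomial $P_\eps$ realizing $(x,h+\eps)$.
It can be chosen so that $P_\eps\to P$ as $\eps\to0$.
\end{lem}

\begin{proof}
The critical points of $P$ are simple, so they have holomorphic continuations $c_i(f)$.
Set $t_i=\sigma(x_i)$.
For $i\in J$, Theorem \ref{t:stab} applies to the ray of argument $t_i$.
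Define a holomorphic map $H^\eps$ from a neighborhood of $P$ to $\C^{d-1}$ by
$$
H^\eps_i(f)=
\begin{cases}
f(c_i(f))-R_f(t_i,d\eps_i), & i\in J,\\
\varphi_f(f(c_i(f)))-\varphi_P(P(c_i)), & i\notin J.
\end{cases}
$$
At a zero of $H^0$, each $c_i(f)$ with $i\in J$ satisfies the same relation as $c_i$.
By Lemma \ref{l:fin}, the zero $P$ of $H^0$ is isolated.
Since $H^\eps\to H^0$ uniformly, $H^\eps$ has a zero $P_\eps$ tending to $P$.

Let us check that $f=P_\eps$ has the required cuts.
Take $i\in J$, and choose a small disk $D$ around $P(c_i)$.
For $f$ near $P$, the component $D'$ of $f^{-1}(D)$ containing $c_i(f)$ maps onto $D$ with degree two.
Choose $\delta>0$ such that, for all $f$ near $P$, the arc $R_f(t_i,[0,d\delta])$ lies in $D$, while the two rays of $\ell_i(x)$ extend to potential $\delta$ and are in $D'$ at that potential.
Below potential $\delta$, these rays are lifts of the arc to $D'$.
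The arc meets the critical value of $f|_{D'}$ exactly at potential $d\eps_i$.
Hence both rays extend down to potential $\eps_i$ and tend to $c_i(f)$.
If $\eps_i=0$, then condition (2) of Definition \ref{d:real} holds, because the finite orbit of $c_i(f)$ is the continuation of that of $c_i$.

Finally, let $i\notin J$.
Then $c_i(f)$ is the only critical point of potential $h(f)=h_i$.
The two rays ending at it are the lifts of the ray from $f(c_i(f))$ to infinity, and they depend continuously on $f$.
Their arguments lie in the finite set $\sigma^{-1}(t_i)$, so they are the same as for $P$.
\end{proof}

\begin{lem}\label{l:limit}
\begin{enumerate}
\item Let $P_m$ realize $(x^m,h^m)$, with at most one positive height for each $m$.
If $x^m\to x\in\ol\Omega$ and $h^m\to0$, then every limit point of the sequence $P_m$ lies in $\Imp(x)$.
\item If $y$ is tame, then $P_y$ realizes $(y,0)$.
\item If tame points $y\in\Omega$ tend to a preperiodic point $x\in\ol\Omega$, then $P_y\to P_x$.
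\end{enumerate}
\end{lem}

\begin{proof}
For (1), use Lemma \ref{l:unfold} to make all heights positive by a small perturbation.

For (2), let $c_i$ be the critical point at which the rays of $\ell_i(y)$ land.
The orbits of the points $c_i$ end in cycles with distinct ray periods, so these orbits are pairwise disjoint.
Thus the $c_i$ are all the critical points.
As none of them is periodic, none lies in the orbit of a critical value.

Claim (3) follows from (1), (2) and the inclusion $\Imp(x)\subset\{P_x\}$.
\end{proof}

\section{Carrots}\label{s:carrots}

Fix a tame point $x\in\Omega$ and an index $j$.
The cuts with indices $i\ne j$ will be called \emph{frozen}.
Let $x(s)$ be the point obtained from $x$ by replacing $x_j$ with $s$, and set
$$
T_j(x)=\{\sigma^m(x_i)\mid i\ne j,\ m\ge1\}.
$$
This set is finite, and it is nonempty since $d\ge3$.
An open interval $I\ni x_j$ is \emph{free} if $x(s)\in\Omega$ and $\sigma(s)\notin T_j(x)$ for all $s\in I$.
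A free interval is bounded, and $\sigma$ is injective on it.
Write $e_j$ for the $j$-th coordinate vector.

\subsection{The carrot modification}

\begin{prop}\label{p:surg}
Let $I$ be free.
There are a number $h>0$ and a continuous family $P_{s,u}\in\Poly_d$, where $s\in I$ and $0<u\le1$, such that $P_{s,u}$ realizes $(x(s),uh\,e_j)$.
Moreover, each $c_i$ with $i\ne j$ satisfies one and the same relation $P^{k_i+n_i}(c_i)=P^{k_i}(c_i)$ throughout the family.
\end{prop}

\begin{proof}
By Lemmas \ref{l:limit}(2) and \ref{l:unfold}, some polynomial $P$ realizes $(x,he_j)$ with $h>0$.
Write $G=G_P$ and $\varphi=\varphi_P$, and measure arguments in $\R/\Z$.
The \emph{carrot}
$$
Q=\{z\mid d^{1/2}h<G(z)<d^{3/2}h,\ \ \arg\varphi(z)\in\sigma(I)\}
$$
contains the critical value $v=P(c_j)$.
Since $I$ is free, $Q$ is disjoint from all forward images of the frozen cuts.

Choose a smooth vector field on $\C$ that is tangent to the level curves of $G$ and is nonzero exactly on $Q$.
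Let $\chi_s$ be the map of its flow that takes $v$ to the point of potential $dh$ and argument $\sigma(s)$.
Then $\chi_s$ is a diffeomorphism that preserves $G$, is the identity off $Q$, and depends smoothly on $s$.
Set
$$
F_s=\chi_s\circ P.
$$
This is a quasi-regular map with $G\circ F_s=dG$.
It coincides with $P$ off the set $P^{-1}(Q)$, which lies in the band $\{d^{-1/2}h<G<d^{1/2}h\}$.
Every orbit visits this band at most once.
Also, $F_s=P$ near the filled Julia set $K_P$, on the frozen cuts, and on their forward images.

On the forward invariant set $V=\{G>d^{1/2}h\}$, consider the map $\beta_u=\varphi|\varphi|^{u-1}$.
It conjugates $F_s$ to $w\mapsto w^d$.
Pull back the standard complex structure by $\beta_u$, spread it over $\{G>0\}$ by pullbacks under $F_s$, and use the standard structure on $K_P$.
We obtain an $F_s$-invariant Beltrami coefficient.
Its dilatation is at most the product of the dilatations of $\beta_u$ and $\chi_s$.
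It is continuous in $(s,u)$ at almost every point.

Let $\psi$ be the integrating map that fixes $0$ and $1$.
By the measurable Riemann mapping theorem, $\psi$ depends continuously on $(s,u)$.
The map $\beta_u\circ\psi^{-1}$ is conformal near infinity.
Post-compose $\psi$ with the affine map that makes it of the form $z+O(1/z)$; this affine map is also continuous in $(s,u)$.
Then
$$
P_{s,u}=\psi\circ F_s\circ\psi^{-1}
$$
is a monic centered polynomial with B\"ottcher coordinate $\beta_u\circ\psi^{-1}$.
It depends continuously on $(s,u)$, and $P_{x_j,1}=P$.

The critical points of $P_{s,u}$ are the points $\psi(c_i)$.
Near $K_P$, the map $\psi$ conjugates $P$ to $P_{s,u}$.
Therefore, for $i\ne j$, the relation for $c_i$ and condition (2) of Definition \ref{d:real} are preserved.

Let $R$ be a ray of a frozen cut, or a forward image of such a ray.
The curve $\psi(R\cap V)$ lies on the ray of $P_{s,u}$ with the same argument.
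Since $F_s=P$ on all these rays, and they contain no critical points, pulling back shows that the entire curve $\psi(R)$ is a smooth ray.
Thus the frozen cuts persist.

Finally, $P_{s,u}(\psi(c_j))=\psi(\chi_s(v))$ has potential $udh$ and argument $\sigma(s)$.
Hence $\psi(c_j)$ has potential $uh$.
The arguments of the two rays ending at it are continuous in $(s,u)$ and lie in $\sigma^{-1}(\sigma(s))$.
At $(x_j,1)$ they are the endpoints of $\ell_j(x)$.
So they are always the endpoints of $\ell_j(x(s))$.
\end{proof}

\subsection{The limit continuum}
Let the height of the moving cut tend to zero, and set
$$
Z=\bigcap_{\eps>0}\ol{\{P_{s,u}\mid s\in I,\ u<\eps\}}.
$$
As a nested intersection of continua, $Z$ is a continuum.
It lies in $\Cc_d$.

\begin{prop}\label{p:Z}
\begin{enumerate}
\item We have $Z\subset\bigcup_{s\in\ol I}\Imp(x(s))$.
\item If $s\in\ol I$ and $x(s)$ is preperiodic, then $P_{x(s)}\in Z$.
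\item If $g\in Z$, then $n_i\in\Pi(g)$ for all $i\ne j$.
\item We have $Z\subset\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Claim (1) follows from Lemma \ref{l:limit}(1).
For (2), choose $s_m\in I$ tending to $s$, and $u_m\to0$.
Every limit point of $P_{s_m,u_m}$ lies in $Z$ and in $\Imp(x(s))\subset\{P_{x(s)}\}$.

Now take $g\in Z$, and write $g=\lim P_m$, where $P_m=P_{s_m,u_m}$ and $u_m\to0$.
Passing to a subsequence, assume that the marked critical points converge.
This makes $g$ a marked polynomial.

(3) Choose $k$ such that $\theta=\sigma^k(x_i)$ is periodic; its period is $n_i$.
The ray of $g$ with argument $\theta$ lands at a parabolic or repelling point.
In the first case we are done.
In the second case, by Theorem \ref{t:stab}, the landing point is $\lim P_m^k(c_i(P_m))=g^k(c_i(g))$.
So it lies in a critical orbit of $g$.

(4) Let $X$ be the algebraic set of marked polynomials that satisfy the $d-2$ relations from Proposition \ref{p:surg}.
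Its components have dimension at least one.
By Lemma \ref{l:fin}, the function $\varphi_P(P(c_j))$ has finite fibers on the part of $X$ where $c_j$ escapes.
Hence every component containing some $P_m$ is a curve.
Let $X'$ be such a component containing infinitely many $P_m$; then $g\in X'$.

For $i\ne j$, the point $c_i$ is not periodic for $P_m$.
Thus the equation $P^{n_i}(c_i)=c_i$ has finitely many solutions on $X'$.
It follows that, outside a finite subset of $X'$, all $c_i$ with $i\ne j$ are strictly preperiodic.

Parameterize by a disk a local branch of $X'$ at $g$ that contains infinitely many $P_m$.
The point $c_j$ has a bounded orbit at the center, and it escapes for parameters arbitrarily close to the center.
So its iterates do not form a normal family there.
By Lemma \ref{l:montel}, there are points of $X'\sm\{g\}$ arbitrarily close to $g$ at which $c_j$ is mapped to a repelling cycle.
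All but finitely many of them are Misiurewicz.
Hence $g\in\Sigma$.
\end{proof}

\section{Chains}\label{s:chains}

Let $U$ and $S$ be as in Theorem \ref{t:main-a}.
Two distinct $S$-tame points $x,y\in U$ are \emph{adjacent} if they differ in only one coordinate $j$, and $\sigma(s)$ is not a \emph{periodic} element of $T_j(x)$ for any $s$ between $x_j$ and $y_j$.

\begin{lem}\label{l:adj}
If $x$ and $y$ are adjacent, then $P_x$ and $P_y$ belong to a continuum $Z(x,y)\subset\Sigma\sm S$ contained in $\bigcup_{z\in U}\Imp(z)$.
\end{lem}

\begin{proof}
The segment from $x$ to $y$ lies in $U$.
Divide it at the finitely many points $x(s)$ with $\sigma(s)\in T_j(x)$.
For these $s$, the angle $\sigma(s)$ is strictly preperiodic, so the division points are preperiodic.
The interior of each piece contains a tame point, for which the corresponding interval is free.

By Proposition \ref{p:Z}, each piece gives a continuum in $\Sigma$.
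It lies in $\bigcup_{z\in U}\Imp(z)$ and contains the polynomials associated with both ends of the piece.
It misses $S$ by Proposition \ref{p:Z}(3), since there is at least one frozen cut and its period is not in $\Pi(S)$.
Take the union of these continua.
\end{proof}

The moving cut cannot cross the periodic rays in the orbits of the frozen cuts.
The next lemma gets around this obstacle by first moving the frozen cuts slightly, so that they fall on other cycles.

\begin{lem}\label{l:chain}
Any two $S$-tame points $x,y\in U$ are joined by a finite chain of $S$-tame points of $U$ in which consecutive points are adjacent.
\end{lem}

\begin{proof}
Call two points equivalent if they are joined by such a chain.
Choose cycles $C_i$ and $C_i'$ of $\sigma$, for $i=1,\d1ots,d-1$, whose $2(d-1)$ periods are distinct, lie outside $\Pi(S)$, and differ from all periods of $x$ and $y$.
Let $D$ be the set of $z\in U$ such that each $\sigma(z_i)$ is strictly preperiodic and eventually falls in $C_i$.
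This is the intersection of $U$ with a product of dense subsets of $\R$.
Let $H$ be the union of the hyperplanes given by the conditions $\sigma(z_j)\in\bigcup_i C_i$, for all $j$.
It is locally finite and disjoint from $D$.
Define $D'$ and $H'$ in the same way, using the cycles $C_i'$.

First, each of the points $x$, $y$, and each point of $D'$, is equivalent to points of $D$ arbitrarily close to it.
To see this, change the coordinates one at a time by small amounts.
The intermediate points are $S$-tame by the choice of the periods.
Consecutive points are adjacent, since $\sigma(z_j)$ is not periodic and $T_j(z)$ is finite.
Similarly, each point of $D$ is equivalent to points of $D'$ arbitrarily close to it.

Second, any two points of $D$ in the same component of $U\sm H$ are equivalent.
Indeed, they can be joined inside this open connected set by a polygonal path with vertices in $D$ and with sides parallel to the axes.
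The endpoints of each side are adjacent.
The same holds for $D'$ and $H'$.

Finally, take two components of $U\sm H$ with a common facet.
Since $H$ and $H'$ have no hyperplane in common, some ball in $U\sm H'$ is centered on this facet.
The ball contains points of $D$ from both components.
These points are equivalent to points of $D'$ in the ball, hence to each other.
As $U$ is convex, any two components of $U\sm H$ are linked by a finite sequence of common facets.
Thus all points of $D$ are equivalent, and so are $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main-a}]
Let $N(U,S)$ be the union of the continua $Z(x,y)$ over all adjacent pairs in $U$.
By Lemmas \ref{l:adj} and \ref{l:chain}, it has all the required properties.
\end{proof}

\section{Walls}\label{s:walls}

In this section we prove claim (3).
The mechanism is that of Lavaurs \cite{La}: near a parabolic map, a critical point escapes for some phases and does not for others.
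We show that a connected subset of $\Sigma$ cannot skip a phase.

\subsection{Rotation numbers}
Let $z$ be a fixed point of $P\in\Cc_d$ with $|P'(z)|\ge1$.
If $P'(z)=e^{2\pi i\theta}$, set $\rot(P,z)=\theta\in\R/\Z$.
If $z$ is repelling, let $\rot(P,z)$ be the rotation number of the rays landing at $z$; this number is rational.

The function $\rot$ is continuous.
At a repelling point it is locally constant, by Theorem \ref{t:stab}.
At a neutral point, continuity follows from the Pommerenke--Levin--Yoccoz inequality \cite{Hu}.
This inequality implies that, for a repelling fixed point with rotation number $p/q$, some logarithm $\Lambda$ of the multiplier satisfies
$$
|\Lambda-2\pi ip/q|^2\le 2\log d\cdot\mathrm{Re}\,\Lambda .
$$

\begin{lem}\label{l:wall}
Let $P_0\in\Sigma$ have a fixed point $z_0$ of multiplicity two.
Assume the following.
\begin{enumerate}
\item There are maps $P_m\to P_0$ in $\Sigma$ with fixed points $z_m\to z_0$ of multipliers $e^{2\pi i\alpha_m}$, where $\alpha_m>0$ and $\alpha_m\to0$.
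\item There are a neighborhood of $(P_0,z_0)$ and positive irrational numbers $\theta_k\to0$ with the following property: no pair $(P,z)$ in this neighborhood satisfies $P\in\Cc_d$, $P(z)=z$ and $P'(z)=e^{2\pi i\theta_k}$.
\end{enumerate}
Then $\Sigma$ is not locally connected at $P_0$.
\end{lem}

\begin{proof}
A map $P\in\Sigma$ near $P_0$ has two fixed points near $z_0$, counted with multiplicity.
Neither is attracting.
Their rotation numbers are close to $0$, so we may view them as small real numbers.
Let $\omega(P)$ be the larger one.
The function $\omega$ is continuous, $\omega(P_0)=0$, and $\omega(P_m)\ge\alpha_m>0$.

On any small connected neighborhood of $P_0$ in $\Sigma$, the function $\omega$ would therefore take the value $\theta_k$ for large $k$.
A fixed point with an irrational rotation number is neutral.
This contradicts (2).
\end{proof}

\subsection{Two phases}

\begin{lem}\label{l:line}
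In the setting of Theorem \ref{t:lav}, assume that no critical orbit of $g$ contains $0$.
Then the $\Psi$-image of some horizontal line contains both a repelling periodic point and an escaping point of $g$.
\end{lem}

\begin{proof}
Suppose not.
Let $J$ be the Julia set of $g$, and let $A$ be the $\Psi$-preimage of the basin of infinity.
The union of the horizontal lines meeting $A$ is open and contains no preimages of repelling periodic points.
These preimages are dense in $\Psi^{-1}(J)=\partial A$, so the union misses $\partial A$.
Thus $A$, and hence also $\Psi^{-1}(J)$, is a union of horizontal lines.

Iterated preimages of $0$ are dense in $J$.
So there is a point $w$ with $\Psi'(w)\ne0$ and $g^m(\Psi(w))=0$ for some $m$.
By the assumption on critical orbits, $g^m\circ\Psi$ is univalent near $w$.
It maps the horizontal line through $w$ to a curve in $J$ that passes smoothly through $0$.
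This is impossible, since the basin $B$ contains a sector at $0$ of opening greater than $\pi$.
\end{proof}

\begin{thm}\label{t:nlc}
Some polynomial $P_0\in\Sigma$ satisfies the assumptions of Lemma \ref{l:wall}.
\end{thm}

\begin{proof}
Consider the polynomials
$$
f_{\lambda,u}(z)=\lambda\int_0^z(1-t)(1-t/u)^{d-2}\,dt,\qquad \lambda,u\in\C\sm\{0\}.
$$
They fix $0$ with multiplier $\lambda$, and their critical points are $1$ and $u$.
Set $g_u=f_{1,u}$.

\emph{Step 1: a parabolic map.}
The map $g_1$ has only one critical point, which must lie in the parabolic basin of $0$.
As $g_1''(0)\ne0$, the point $u$ lies in the parabolic basin of $g_u$ for all $u$ near $1$.
On the other hand, $g_u(u)=\frac u{d-1}-\frac{u^2}{d(d-1)}$, and it follows that $u$ escapes if $|u|$ is large.

The boundary of the set of $u$ that escape under $g_u$ therefore separates $\C\sm\{0\}$, so it is uncountable.
Only countably many $u$ have $g_u''(0)=0$ or a critical orbit containing $0$, since neither happens for $u=1$.
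Choose a boundary point $u_0$ outside this countable set, and put $g=g_{u_0}$.
We use the notation of Theorem \ref{t:lav} for $g$.

The functions $\xi_m(u)=g_u^m(u)$ do not form a normal family near $u_0$.
By Zalcman's lemma \cite{Za}, there are $u_\nu\to u_0$, $r_\nu\to0$ and integers $N_\nu$ such that
$$
\xi_{N_\nu}(u_\nu+r_\nu\zeta)\to E(\zeta)
$$
locally uniformly, where $E$ is a nonconstant entire function.

\emph{Step 2: the phases.}
Take the horizontal line from Lemma \ref{l:line}.
Infinitely many points of $B$ are mapped to it by $\Phi$, and $E$ omits at most one value.
So there are $\zeta_0\in\C$ and $\tau_0,\tau_1\in\R$ such that $b=E(\zeta_0)\in B$, the point $L_{\tau_0}(b)$ escapes, and $y=L_{\tau_1}(b)$ is a repelling periodic point.
Escaping is an open condition, so we may take $\tau_0$ irrational.

Choose a closed disk $K\subset B$ centered at $b$ such that all points of $L_{\tau_0}(K)$ escape.
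Choose a closed disk $D$ centered at $\zeta_0$ such that $E(D)\subset\operatorname{int}K$ and
$$
\eta=\min_{\partial D}|L_{\tau_1}\circ E-y|>0 .
$$
By Theorem \ref{t:lav}, there are an integer $k_0$ and an open neighborhood $\Nc$ of $g$, among degree $d$ polynomials fixing $0$, such that the following holds for $f\in\Nc$ and $k\ge k_0$:
\begin{enumerate}
\item[(a)] if $f'(0)=e^{2\pi i/(k-\tau_0)}$, then all points of $K$ escape under $f$;
\item[(b)] if $f'(0)=e^{2\pi i/(k-\tau_1)}$, then $|f^k-L_{\tau_1}|<\eta/4$ on $K$;
\item[(c)] $f''(0)\ne0$, and $y$ has a repelling continuation $y(f)$ with $|y(f)-y|<\eta/4$.
\end{enumerate}

\emph{Step 3: the approximating maps.}
Fix a large $\nu$, and write $N=N_\nu$ and $u(\zeta)=u_\nu+r_\nu\zeta$.
For all $\zeta\in D$, the map $f=g_{u(\zeta)}$ then satisfies
$$
f\in\Nc,\quad f^N(u(\zeta))\in\operatorname{int}K,\quad
|L_{\tau_1}(f^N(u(\zeta)))-L_{\tau_1}(E(\zeta))|<\eta/4 .
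$$
Set $\lambda_k=e^{2\pi i/(k-\tau_1)}$.
By compactness of $D$, the same holds for $f=f_{\lambda_k,u(\zeta)}$ when $k$ is large.
For these maps, (b) and (c) show that the function
$$
\zeta\mapsto f^{k+N}(u(\zeta))-y(f)
$$
differs from $L_{\tau_1}\circ E-y$ by less than $\eta$ on $\partial D$.
By Rouch\'e's theorem, it has an isolated zero $\zeta_k\in D$.
Put $f_k=f_{\lambda_k,u(\zeta_k)}$.

We claim that $f_k$ is a limit of Misiurewicz polynomials.
The equation $f_{\lambda,u}^{k+N}(u)=y(f_{\lambda,u})$ defines a curve through $f_k$.
Parameterize one of its local branches by a small disk.
Since the zero $\zeta_k$ is isolated, $\lambda$ is not constant on the branch.
So $|\lambda|-1$ takes both signs in every neighborhood of the center.

Where $|\lambda|<1$, the fixed point $0$ attracts a critical point with an infinite orbit, and this must be the point $1$.
Suppose that the iterates of $1$ formed a normal family near the center.
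Then they would tend to $0$ on a whole neighborhood of the center.
Where $|\lambda|>1$, this forces $f^m_{\lambda,u}(1)=0$ for some $m$.
One of these countably many equations would then hold identically, contrary to the orbit being infinite where $|\lambda|<1$.
Thus Lemma \ref{l:montel} applies to the critical point $1$, and the claim follows.

\emph{Step 4: the limit.}
Along a subsequence, $\zeta_k\to\zeta_*\in D$ and $f_k\to f_*=g_{u(\zeta_*)}$.
Let $P_0\in\Poly_d$ be affinely conjugate to $f_*$, and let $z_0$ correspond to $0$.
By (c), this fixed point has multiplicity two.
By Step 3, suitable affine conjugates of the $f_k$ lie in $\Sigma$ and tend to $P_0$.
Hence $P_0\in\Sigma$, and assumption (1) of Lemma \ref{l:wall} holds.

Now let $P\in\Poly_d$ be close to $P_0$, and let $z$ be a fixed point of $P$ close to $z_0$.
Then $P$ is affinely conjugate to a map $f\in\Nc$ close to $f_*$, with $z$ corresponding to $0$.
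Since $f_*^N(u(\zeta_*))\in\operatorname{int}K$, some critical point of $f$ is mapped to $K$ by $f^N$.
If $P'(z)=e^{2\pi i/(k-\tau_0)}$ with $k\ge k_0$, then this critical point escapes, by (a).
Thus assumption (2) holds with $\theta_k=1/(k-\tau_0)$ for large $k$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

Claim (3) follows from Lemma \ref{l:wall} and Theorem \ref{t:nlc}.
It remains to prove claims (1) and (2).

\subsection{Connectedness}
We may assume that $S\subset\Sigma$; the set $S$ may be empty.
By Theorem \ref{t:main-a} and Lemma \ref{l:limit}(3), the closure of $N(\Omega,S)$ contains $P_x$ for every preperiodic $x\in\ol\Omega$.
By Lemma \ref{l:cells}(2), every Misiurewicz polynomial is of this form for some cell $\Omega$.
Hence the union of the sets $N(\Omega,S)$ over all cells is dense in $\Sigma$.

Choose $\theta$ such that $\sigma(\theta)$ is strictly preperiodic, with eventual period $n\notin\Pi(S)$.
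Let $P_*$ be the Misiurewicz polynomial whose portrait consists of the single set $\theta+\frac1d\Z$.
Since $n\in\Pi(P_*)$, we have $P_*\notin S$.
By Lemma \ref{l:cells}(3), the map $P_*$ lies in the closure of every $N(\Omega,S)$.
Therefore, the set
$$
\{P_*\}\cup\bigcup_\Omega N(\Omega,S)
$$
is connected.
It is contained in $\Sigma\sm S$ and is dense there.
Thus $\Sigma\sm S$ is connected, which proves claim (1).

\subsection{Local connectivity}

\begin{thm}\label{t:lc}
Let $P\in\Sigma$.
Suppose that every set $\Imp(x)$ containing $P$, for every cell $\Omega$ and every $x\in\ol\Omega$, is finite.
Then $\Sigma$ is locally connected at $P$.
\end{thm}

\begin{proof}
Fix $r>0$.
For a cell $\Omega$ and an open ball $W$ centered at $x\in\ol\Omega$, let $Y_W$ be the closure of $N(W\cap\Omega,\varnothing)$.
This is a continuum in $\Sigma$.
By upper semicontinuity, it lies in any prescribed neighborhood of $\Imp(x)$ if $W$ is small.
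It meets $\Imp(x)$ by Lemma \ref{l:limit}, since it contains $P_y$ for tame points $y$ tending to $x$.

If $P\notin\Imp(x)$, choose $W$ so small that $P\notin Y_W$.
If $P\in\Imp(x)$, surround the finitely many points of $\Imp(x)$ by disjoint open balls of radius less than $r$, and choose $W$ so that $Y_W$ lies in their union.
Being connected, $Y_W$ lies in one of these balls.
In both cases, either $P\notin Y_W$, or $Y_W$ lies within distance $r$ of $P$.

Modulo integer translations, there are finitely many cells, and their closures are compact.
Cover them by finitely many of the chosen balls $W$.
The corresponding continua $Y_W$ contain all $P_y$ with $y$ tame, so their union is $\Sigma$.
The union of those that contain $P$ is therefore a connected neighborhood of $P$ in $\Sigma$.
Its diameter is at most $2r$.
\end{proof}

\subsection{Proofs of Corollaries \ref{c:tce} and \ref{c:model}}

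\begin{proof}[Proof of Corollary \ref{c:tce} and claim (2)]
If $P\in\Imp(x)$, then $P$ lies in the impression of $\Theta(x)$, which is finite by Theorem \ref{t:tce}.
So $\Imp(x)$ is finite, and Theorem \ref{t:lc} applies.
By the first part of Theorem \ref{t:tce}, the corollary covers $\mub$-almost every point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:model}]
By Lemma \ref{l:cells}, the space of critical portraits is a continuous image of a finite disjoint union of compact convex polytopes.
Every Hausdorff continuous image of such a union is locally connected.
By claim (3), the set $\Sigma$ is not.
\end{proof}

\end{document}
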